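\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\BH}{\mathbf H}
\newcommand{\R}{\mathbf R}
\newcommand{\BC}{\mathbf C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Minimal Surfaces and Unbounded Geometry]{Existence of Minimal Surfaces in Hyperbolic $3$-manifolds with Unbounded Geometry}
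\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every geometrically infinite end with unbounded geometry in a hyperbolic $3$-manifold contains infinitely many disjoint, embedded, stable minimal surfaces of finite area. If the end has no cusps, the surfaces are closed and isotopic to its cross section. This answers a question of Coskunuzer, Huang, Lowe and Vargas Pallete, who obtained a conditional result for doubly degenerate manifolds with bounded geometry.

The main step is to show that the leaves of a local foliation by finite area minimal surfaces cannot pinch, even if the ambient hyperbolic metric is incomplete. For the ends without cusps that our theorem does not cover, the same conclusion holds unless some closed hyperbolic $3$-manifold is fibered by minimal surfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

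In a closed irreducible Riemannian $3$-manifold, one obtains a stable minimal surface by minimizing area in an incompressible isotopy class \cite{MSY}. In a hyperbolic $3$-manifold of infinite volume this can fail, because a geometrically infinite end has cross sections of bounded area and a minimizing sequence may be lost in it. Coskunuzer \cite{Co} used shrinkwrapping to find a closed embedded minimal surface in all such manifolds except geometrically infinite products, handlebodies, and manifolds with rank-1 cusps.

Coskunuzer, Huang, Lowe and Vargas Pallete \cite[Theorem 1.2]{CHLV} then proved an alternative for doubly degenerate manifolds $S\times\R$ with bounded geometry. Either all of them contain a closed minimal surface isotopic to $S$, or one of them is foliated by such surfaces. They asked whether doubly degenerate manifolds with unbounded geometry contain finite area minimal surfaces \cite[Question 7.2]{CHLV}. We answer this question. Our result is unconditional, gives infinitely many surfaces, and applies to a single end of an arbitrary manifold.

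\textbf{Our hyperbolic $3$-manifolds are complete and orientable. Except for geometric limits, they have finitely generated fundamental group.} An end has \emph{unbounded geometry} if it contains arbitrarily short closed geodesics.

\begin{thm}[Ends with Unbounded Geometry]\label{thm:main}
For every surface $S$ of finite type there is $\epsilon(S)>0$ with the following property. Let $\E\simeq S\times[0,\infty)$ be a geometrically infinite end of a hyperbolic $3$-manifold. Suppose that $\E$ contains infinitely many closed geodesics shorter than $\epsilon(S)$, as it does if it has unbounded geometry. Then there is a sequence of disjoint, complete, properly embedded, stable minimal surfaces of finite area exiting $\E$. If $S$ is closed, they can be taken closed and isotopic to $S\times\{0\}$.
\end{thm}

\begin{cor}\label{cor:dd}
Every doubly degenerate manifold $S\times\R$ with unbounded geometry contains infinitely many complete, embedded, stable minimal surfaces of finite area. If it has no cusps, they can be taken closed and isotopic to $S$.
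\end{cor}

The obstruction, as in \cite{CHLV}, is a minimal foliation of a geometric limit. Hass \cite{Ha}, in work originating in conversations with Thurston, showed that certain short geodesics prevent minimal fibrations. This was developed by Huang--Wang \cite{HW} and Farre--Vargas Pallete \cite{FV}. These results need the geodesic to have enough twist compared with its length. Without twist, least area surfaces can come very close to the core of a Margulis tube; see Bowditch's example in \cite{Co}. The limit surfaces then have cusps.

We treat all degenerations at once. By a \emph{leaf} we mean an equivariant stable minimal surface of finite area which is not isolated among minimal surfaces with the same holonomy (Definition \ref{def:leaf}). The holonomy is not assumed to be discrete.

\begin{thm}[Compactness for Local Minimal Foliations]\label{thm:compact}
For every surface $S$ of finite type there is $\delta(S)>0$ such that no leaf of type $S$ has a closed geodesic shorter than $\delta(S)$ in its induced metric.
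\end{thm}

It follows that the holonomy of a leaf is always discrete, faithful and doubly degenerate (Lemma \ref{lem:thick}). For ends without short geodesics we do not obtain an unconditional result. We do reduce the problem to the Hass--Thurston conjecture for \emph{closed} manifolds, which the alternative of \cite{CHLV} does not do.

\begin{thm}[Alternative for the Remaining Ends]\label{thm:alt}
At least one of the following holds.
\begin{itemize}
\item Every geometrically infinite end without cusps satisfies the conclusion of Theorem \ref{thm:main}.
\item Some closed hyperbolic $3$-manifold fibers over the circle with minimal fibers.
\end{itemize}
\end{thm}

We prove Theorem \ref{thm:compact} by induction on the topology. If it fails, there is a foliation whose leaves pinch along necks which resemble parabolic catenoids. The two sides of each neck drift apart, and the flux through the neck decreases at a polynomial rate. On the other hand, Sullivan's rigidity theorem makes deformations of the moving thick parts grow or decay exponentially. These two rates are incompatible once we know that the set of nearly pinched minimal surfaces is definable in an o-minimal structure.

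Several ingredients are adapted from earlier work. The analytic dichotomy in Lemma \ref{lem:arc} goes back to Anderson \cite{An}; see \cite[Lemma 4.1]{CHLV}. Deducing hyperbolicity from Sullivan's theorem follows McMullen \cite{Mc} and Kapovich \cite{Ka}. To describe necks we use the loop group method of \cite{DPW}, in the spirit of work on Delaunay ends \cite{KRS,Ra} and on opening nodes \cite{Tr}. The use of definability at the boundary of a moduli space is inspired by \cite{BKT}, and Lemma \ref{lem:sard} is a quantitative Sard argument of the kind found in \cite{YC}.

\subsubsection*{Organization of the paper} Section \ref{sec:back} collects background. Section \ref{sec:local} studies leaves and reduces Theorem \ref{thm:compact} to a single pinching foliation. Section \ref{sec:necks} proves the definability statement, and Section \ref{sec:compact} proves Theorem \ref{thm:compact}. Theorems \ref{thm:main} and \ref{thm:alt} are proved in Section \ref{sec:ends}, which can be read directly after Section \ref{sec:local}. Section \ref{sec:final} lists what remains open.

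\section{Background}\label{sec:back}

We use the upper half space $\BH^3=\{(x,y,z):z>0\}$. Let $\g$ be the space of Killing fields, with the norms $|K|_p=|K(p)|+|\nabla K(p)|$. A parabolic is \emph{normalized} if it is the translation $x\mapsto x+1$. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$.

\subsection{Geometrically Infinite Ends}
By tameness \cite{Ag,CG}, each end of the complement of the cusps of $\M$ has a product neighborhood. We add to it the adjacent halves of rank-1 cusps, and write each of them as $\{z\ge z_0,\ y\ge0\}/(x\mapsto x+1)$. This gives a region $\E=S\times[0,\infty)$ whose level surface $S_s$ is $\{y=s\}$ in each half cusp. The region $\E_s=S\times[0,s]$ has finite volume. A sequence of subsets of $\E$ \emph{exits} if it eventually misses each $\E_s$.

\begin{lem}\label{lem:ends}
\begin{enumerate}
\item \cite{Bo,Ca1} If $\E$ is geometrically infinite, there is an exiting sequence of piecewise smooth maps $S\to\E$ of area at most $2\pi|\chi(S)|$. Each lies in some $\E_s$ and is properly homotopic there to a level surface.
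\item \cite{Ca2} If a doubly degenerate manifold covers a hyperbolic $3$-manifold of infinite volume, then the covering is finite.
\end{enumerate}
\end{lem}

The maps in (1) are simplicial hyperbolic surfaces. Part (2) is the covering theorem of Thurston and Canary, applied to both ends.

\subsection{Stable Minimal Surfaces of Finite Area}
Let $S$ be connected and oriented, of genus $h$ with $n$ punctures, and $\chi(S)<0$. Its \emph{complexity} is $3h-3+n$. A \emph{stable surface of type $S$} consists of a representation $\rho:\pi_1S\to PSL_2(\BC)$ and a $\rho$-equivariant minimal immersion $u:\widetilde S\to\BH^3$. We require that the induced metric on $S$ is complete with finite area, and that $-\Delta+2-|A|^2\ge0$ on $S$. Here $A$ is the second fundamental form. The unit normal is denoted by $N$. We use three standard facts.

\begin{itemize}
\item[(S1)] The universal cover is stable \cite{FS}, so $A$ and its derivatives satisfy universal bounds \cite{Sc}. The curvature therefore lies in $[-C,-1]$, and positive Jacobi fields satisfy the Harnack estimates $|\nabla^kf|\le C_kf$.
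\item[(S2)] By the Schwarz lemma \cite{Ya}, the induced metric is uniformly bi-Lipschitz to the conformal hyperbolic metric. A sequence of stable surfaces of type $S$, with injectivity radius bounded below at the base points, subconverges smoothly up to isometries and diffeomorphisms. The limit is a stable surface whose type is a component of the complement of a possibly empty multicurve in $S$.
\item[(S3)] If $g\in\pi_1S$ moves $p\in\widetilde S$ by a small distance $l$, then $\rho(g)=\exp K$ with $|K|_{u(p)}\asymp l$. This follows from (S1). The field $K$ is locally independent of $p$. If the same $K$ occurs with $l\to0$, then $K$ is nilpotent and $\rho(g)$ is parabolic.
\end{itemize}

\begin{lem}\label{lem:cusp}
The holonomy of a stable surface is non-elementary, and it is parabolic on each cusp. When this parabolic is normalized, the cusp contains a graph $y=w(x,z)$ over $\{z\ge z_1\}$ with $|\nabla^kw|\le C_ke^{-z/C}$ for $k\ge1$. The constants are universal.
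\end{lem}

\begin{proof}
Take a conformal coordinate $s+i\sigma$ on the cusp, with $\sigma\in\R/\mathbf Z$. Then $|du|\asymp1/s$. By (S3) the holonomy is parabolic and $z\asymp s$. The form $A$ is the real part of a holomorphic quadratic differential whose coefficient is $O(s^{-2})$, and hence $O(e^{-2\pi s})$. In the hyperboloid model, $u$ and $du$ grow polynomially on the strip $0\le\sigma\le1$. So $N$ converges exponentially to a vector fixed by the parabolic. The cusp is thus exponentially close to an invariant plane $\{y=\mathrm{const}\}$, and elliptic estimates give the bounds.

If $\rho$ fixed a point at infinity, the gradient of a Busemann function would give a bounded vector field on $S$ with divergence at least $1$. This is impossible on a complete surface of finite area. An invariant pair of points is excluded by passing to a double cover. A fixed point in $\BH^3$ is excluded by the parabolics or, for closed $S$, by the maximum principle.
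\end{proof}

\subsection{Deformations of the Holonomy}
Let $\X(S)$ be the complex manifold of conjugacy classes of non-elementary representations which are parabolic at the punctures. Its tangent space consists of the classes $v\in H^1(\pi_1S,\g)$ which vanish on the peripheral subgroups. A \emph{primitive} of a cocycle $v$ is a smooth map $\Xi:\widetilde S\to\g$ which is locally constant in the cusps and satisfies $\Xi(gp)=\rho(g)_*\Xi(p)+v(g)$. Evaluating $\Xi(p)$ at $u(p)$ gives a vector field $\Xi(u)$ along $u$. Put
\[
\F_u(v)=\int_S\operatorname{div}_S\Xi(u).
\]
The integrand involves only $d\Xi$, so it has compact support. An invariant vector field which is bounded in $C^1$ has total divergence zero. Hence $\F_u(v)$ depends only on the class $v$. For the same reason, it is the derivative of area along any family of equivariant maps whose holonomy has derivative $v$, provided that in each cusp the variation field is a Killing field plus a field bounded in $C^1$.

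\subsection{Definable Sets}
\emph{Definable} means definable in $\R_{\mathrm{an},\exp}$. These are the sets obtained by first order formulas from polynomials, the exponential function, and restrictions of analytic functions to compact boxes. This structure is o-minimal \cite{DM}. We use the following consequences \cite{vdD}. A definable set has a finite decomposition into $C^1$ cells, compatible with the order of the coordinates. A definable surjection has a definable section. In a definable family of subsets of $\R$, the number of components is bounded. In a definable family of functions of one variable, the number of intervals needed to make each function $C^1$ and monotone is bounded.

\section{Local Minimal Foliations}\label{sec:local}

\subsection{Leaves and Their Flows}
H\"older norms of invariant functions are computed on the universal cover.

\begin{defn}\label{def:leaf}
A stable surface is a \emph{leaf} if there are nonzero invariant functions of arbitrarily small $C^{2,\alpha}$ norm whose normal graphs are minimal.
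\end{defn}

By Lemma \ref{lem:cusp}, it is enough that the surface is a smooth limit on compact sets of other stable surfaces with the same type and holonomy.

\begin{lem}\label{lem:arc}
The small minimal normal graphs over a leaf form an analytic arc of leaves. Its normal velocity is a bounded positive Jacobi field.
\end{lem}

\begin{proof}
The operator $\Delta-2:C^{2,\alpha}\to C^{0,\alpha}$ is invertible and $A$ decays in the cusps. So the Jacobi operator is Fredholm of index zero. It has a kernel, since the surface is not isolated. A bounded Jacobi field has finite energy and minimizes the second variation, so the kernel is spanned by a function $f>0$.

By the analytic implicit function theorem, for small $r$ there is a unique small $w_r$ with $\int w_rf=r$ whose graph has mean curvature $\Psi(r)f$ for some number $\Psi(r)$. The function $\Psi$ is analytic and its zeros accumulate at $0$, so $\Psi\equiv0$. The normal velocity is a bounded Jacobi field close to $f$. It is positive on a large compact set. The maximum principle makes it positive in the cusps, where $|A|^2<2$. In particular the graphs are stable.
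\end{proof}

We parametrize the arc so that $\partial_tu_t=fN$ with $\sup f=1$, and call it the \emph{flow} of the leaf. By (S1), the induced metric changes at a rate at most $Cf$, with similar bounds for its derivatives. Thus $u_t$ converges to a leaf at any finite time, and the flow extends to all $t\in\R$. Reversing the orientation of $S$ reverses time. By the maximum principle, $f$ attains its maximum at bounded distance from the complement of the cusps. The function $\F_{u_t}(v)$ is analytic in the parameter $r$ above, so if it is constant on an interval then it is constant on $\R$.

\begin{lem}\label{lem:limit}
Let $u^n_r$, $0\le r\le r_0$, be segments of flows of type $S$, reparametrized to have speed $1$ at a point $p_n\in S$. Suppose the injectivity radius of $u_0^n$ at $p_n$ is bounded below. Along a subsequence, $(u^n_r,p_n)$ converges for every $r$ to a stable surface $u_r$. The complexity of $u_r$ is lower semicontinuous in $r$. On an interval where it is constant, the $u_r$ are leaves of one flow.
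\end{lem}

\begin{proof}
By (S1), the speed on the ball of radius $R$ about $p_n$ lies between $e^{-CR}$ and $e^{CR}$. So the families are equicontinuous in the pointed smooth topology, and a subsequence converges by (S2). A compact core of $u_r$ moves smoothly, with positive speed, to an essential subsurface of $u_{r'}$ for $r'$ near $r$. This proves semicontinuity. If the complexities agree, this subsurface is a core of $u_{r'}$, so the holonomies agree. Then $u_r$ is a leaf, and Lemma \ref{lem:arc} applies.
\end{proof}

\subsection{Leaves without Short Geodesics}
For a leaf $u$ and $v\in T_\rho\X(S)$, let $|v|_u$ be the infimum of $\sup|d\Xi|$ over primitives which are locally constant in cusp neighborhoods of a fixed size. On a compact family of leaves, this is uniformly equivalent to any continuous norm.

\begin{lem}\label{lem:thick}
Suppose Theorem \ref{thm:compact} holds for $S$, and let $(\rho,u_t)$ be a flow of type $S$.
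\begin{enumerate}
\item The representation $\rho$ is discrete and faithful, and the $u_t$ foliate $\N=\BH^3/\rho(\pi_1S)$. The manifold $\N$ is doubly degenerate. For some $\epsilon>0$ depending only on $S$, its $\epsilon$-thin part lies in the cusps coming from the punctures of $S$.
\item If $v\in T_\rho\X(S)$ and $\sup_{t\in\R}|v|_{u_t}<\infty$, then $v=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Pull back the hyperbolic metric to $S\times\R$ by $(p,t)\mapsto u_t(p)$. Let $\iota(p,t)$ be the length of the shortest essential loop at $p$ in the leaf $u_t$. It is bounded above, and by (S1), $\log\iota$ is Lipschitz on $S\times\R$. Where $\iota$ is bounded below, $p$ is at bounded distance from the maximum of $f$, so $f$ is bounded below. Hence a path of finite length stays in a compact set, and the metric is complete. This gives discreteness, faithfulness and the foliation.

The same bounds show that the injectivity radius of $\N$ is bounded below wherever $\iota$ is. Points with small $\iota$ lie in the cusps of their leaf. Since the injectivity radius of $\N$ is bounded above, the limit set is the whole sphere. So both ends are geometrically infinite.

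(2) For $j\in\mathbf Z$ choose primitives $\Xi_j$ of a fixed cocycle, with $|d\Xi_j|\le C$ on $u_j$. The difference $\Xi_{j+1}-\Xi_j$ is equivariant and has bounded derivative. The leaves form a compact family modulo diffeomorphisms and have no invariant Killing fields, so this difference is bounded outside the cusps. In a cusp it is a horizontal translation field, of norm at most $C/z$. There $f\ge1/(Cz)$, by comparison with the Jacobi field $\langle\partial_y,N\rangle$. Patching the $\Xi_j$ with a partition of unity in $t$, we obtain $\Xi:\BH^3\to\g$ with cocycle $v$ and $|d\Xi|_p\le C$ at every point $p$.

View Killing fields as holomorphic vector fields on the sphere. For $\zeta=x+iy$ we have $|K(\zeta)|\le Cz|K|_{(\zeta,z)}$. Thus $W_z(\zeta)=\Xi(\zeta,z)(\zeta)$ satisfies $|\partial_zW_z|+|\partial_{\bar\zeta}W_z|\le C$. As $z\to0$ it converges to a continuous vector field $W$ with bounded $\bar\partial W$. The value $W(\zeta)$ is the limit of $\Xi(p)(\zeta)$ along any geodesic ray ending at $\zeta$. So $W$ is defined on the whole sphere, and $W-\rho(g)_*W=v(g)$.

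Therefore $\bar\partial W$ is an invariant bounded Beltrami differential. A finitely generated Kleinian group has no nonzero such differential supported on its limit set \cite{Su}. So $W\in\g$, and $v$ is a coboundary.
\end{proof}

\subsection{Leaves with Short Geodesics}
Let $\gamma$ be a short oriented simple closed geodesic of a leaf, with length $l_\gamma$ and unit tangent $e$. Choose the conormal $\nu$ so that $(e,\nu,N)$ is positively oriented. Write $\rho(\gamma)=\exp K$ as in (S3), and let $K^*=-\frac12\operatorname{curl}K$. This is again a $\rho(\gamma)$-invariant Killing field. For a normalized parabolic, $K=\partial_x$ and $K^*=\partial_y$. The \emph{fluxes}
\[
c_\gamma=\int_\gamma\langle K^*,\nu\rangle,\qquad c'_\gamma=\int_\gamma\langle K,\nu\rangle
\]
are $O(l_\gamma^2)$. By minimality, they do not change when $\gamma$ is moved by a homotopy in the leaf.

\begin{lem}[Monotonicity of Flux]\label{lem:flux}
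There is $\delta_0>0$ such that, along any flow, if $l_\gamma\le\delta_0$ then
\[
-\dot c_\gamma\ge\tfrac12\,l_\gamma^2\max_\gamma f\qquad\text{and}\qquad|\dot c'_\gamma|\le-\dot c_\gamma .
\]
\end{lem}

\begin{proof}
Consider a Killing field with normal component $J$. We differentiate its flux, using $\operatorname{tr}A=0$ and the skew symmetry of its covariant derivative. The result is $\int_\gamma(J\partial_\nu f-f\partial_\nu J)$.

Take a sequence with $l_\gamma\to0$, and base the universal covers at points $p\in\gamma$. Along a subsequence the immersions, the functions $f/f(p)$ and the fields $K/l_\gamma$ converge. The limit field $K_0$ is tangent to the limit surface. In Fermi coordinates about the limit geodesic, the metric is $dr^2+\varphi(r)^2d\sigma^2$ and $K_0=\partial_\sigma$. Here $\varphi(0)=1$ and $\varphi'(0)=0$, and $\varphi''(0)\ge1$ because the curvature is at most $-1$.

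The normal component of $K_0$ is zero. That of $K_0^*$ is $-\frac12dK_0^\flat(e,\nu)=\varphi'$. So, after division by $l_\gamma^2f(p)$, the quantity $\dot c'_\gamma$ tends to $0$ and $\dot c_\gamma$ tends to $-\varphi''(0)$.
\end{proof}

\begin{defn}
A \emph{pinching ray} is a flow $u_t$, $t\ge0$, together with a nonempty multicurve $\Gamma$. We require that $l_\gamma(t)\to0$ for $\gamma\in\Gamma$, and that the lengths of all other simple closed geodesics are bounded below. The components of $S\setminus\Gamma$ are called \emph{pieces}.
\end{defn}

By (S3), $\rho(\gamma)$ is parabolic for every $\gamma\in\Gamma$.

\begin{lem}\label{lem:ray}
If Theorem \ref{thm:compact} fails for $S$ and holds in lower complexity, then there is a pinching ray of type $S$.
\end{lem}

\begin{proof}
Let $k\ge1$ be the largest number such that leaves of type $S$ can have $k$ arbitrarily short simple closed geodesics. Choose $\delta<\delta_0$ such that no leaf has $k+1$ of length at most $\delta$, and such that $\delta<\delta(Y)$ for all $Y$ of lower complexity.

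We first find a flow along which $k$ curves have length at most $\delta$ for a half line of times. Take leaves $u^n_0$ with $k$ curves of length at most $1/n$. We may assume that one of these curves, $\gamma_n$, is the first to reach length $\delta$, at a time $t_n>0$. Choose $p_n\in\gamma_n$ at time $t_n$ and flow backwards until $p_n$ has moved a small distance $r_0$, independent of $n$. Meanwhile the metric near $\gamma_n$ changes little, so its length stays above $\delta/2$. In particular all the times involved tend to $+\infty$.

Apply Lemma \ref{lem:limit}, and choose $r$ in the open set where the complexity of the limit is largest. This limit is a leaf with a closed geodesic of length at most $\delta$, so it has type $S$. The flows then converge on compact time intervals. Along the limit flow, the $k$ curves have length at most $\delta$ for all negative times. We reverse time.

For each of the $k$ curves put $\varsigma(t)=\int_0^t\max_\gamma f$. As a function of $\varsigma$, $\log l_\gamma$ is Lipschitz. Also $l_\gamma^2$ is integrable in $\varsigma$ by Lemma \ref{lem:flux}, because $c_\gamma$ is bounded. So $l_\gamma\to0$ if $\varsigma\to\infty$, and $l_\gamma$ is bounded below otherwise. If all $k$ lengths were bounded below, (S1) would give $f\asymp1$ on these curves, and then $\varsigma\to\infty$. Hence the set $\Gamma$ of curves with $l_\gamma\to0$ is nonempty.
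\end{proof}

\section{Minimal Surfaces with Long Necks}\label{sec:necks}

In this section we fix a pinching ray, and show that up to change of marking it lies in finitely many definable families.

Let $\gamma^+$ be the side of $\gamma\in\Gamma$ into which $\nu$ points, and $\gamma^-$ the other side. A \emph{chart} consists of a relatively compact coordinate ball $O_Y\subset\X(Y)$ for each piece $Y$, and an element $g_{\gamma^\pm}$ for each side. This element lies in the group of the piece adjacent to a fixed lift of $\gamma$ on that side. We require that it moves the fixed point of $\gamma$, for all representations in the closure of the ball. Suppose that the restrictions of a representation $\rho'$ lie in the balls. Its coordinates are these restrictions $r_Y\in O_Y$, and the numbers
\[
\mu_\gamma=\rho'(g_{\gamma^+})\infty-\rho'(g_{\gamma^-})\infty\in\BC,
\]
computed with $\rho'(\gamma)$ normalized. The centralizer of $\rho'(\gamma)$ is the group of horizontal translations, so these coordinates identify the set of such $\rho'$, up to conjugacy, with $\prod O_Y\times\BC^\Gamma$. A \emph{marking} is a mapping class of $S$ which preserves each curve of $\Gamma$ and each of its sides.

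\begin{thm}\label{thm:tame}
There are finitely many charts, each with a definable set $\D$, and for each large $t$ a choice of a chart and a marking $\phi_t$, such that the following hold.
\begin{enumerate}
\item Each point of $\D$ determines a conformal structure on $S$, a representation in the chart, and an equivariant weakly conformal harmonic map. The functions $r_Y$, $\mu_\gamma$, $c_\gamma$ are definable on $\D$. Along a $C^1$ submanifold of $\D$ the maps vary in a $C^1$ way, uniformly in the cusps up to isometries.
\item The surface $u_t\circ\phi_t$ is given by a point of $\D$. As $t\to\infty$, its restrictions to the pieces form a precompact family of marked surfaces.
\item The coordinates $\mu_\gamma(t)$ of this point satisfy $|\Re\mu_\gamma(t)|\le C$ and $|\Im\mu_\gamma(t)|\asymp1/l_\gamma(t)$.
\end{enumerate}
\end{thm}

\subsection{Model Necks}
A \emph{neck} is a harmonic map $u$ from the strip $\{w=s+i\sigma:|s|\le L\}$ to $\BH^3$ with $u(w+i)=u(w)+(1,0,0)$. The distance between harmonic maps is subharmonic, so a neck is determined by its boundary values. A \emph{model} is a neck of the form $u_0=(\sigma+x(s),y(s),z(s))$. By convexity of the energy there is a unique model with given endpoints $u_0(\pm L)$, and it depends continuously on them. For some constants $k\in\BC$ and $E\in\R$, a model satisfies
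\begin{equation}\label{eq:model}
x'+iy'=kz^2,\qquad z'^2=1+Ez^2-|k|^2z^4,\qquad z''=Ez-2|k|^2z^3.
\end{equation}
Thus $|du_0|^2=2z^{-2}+E$, while $|\partial_su_0|^2-|\partial_\sigma u_0|^2=E$ and $\langle\partial_su_0,\partial_\sigma u_0\rangle=\Re k$. The rescaled quantities $\hat s=s/L$, $\hat z=z/L$, $\hat k=L^2k$, $\hat E=L^2E$ satisfy the same equations for $z$. They depend analytically on $\theta=(\hat z(0),\hat z'(0),\hat k)$.

We recall the part of \cite{DPW} that we need. Identify $p\in\BH^3$ with the Hermitian matrix $F_pF_p^*$, where
\[
F_p=\begin{pmatrix}z^{1/2}&(x+iy)z^{-1/2}\\0&z^{-1/2}\end{pmatrix}.
\]
Let $\Lambda$ be the Banach algebra of $2\times2$ matrix functions on $|\lambda|=1$ with absolutely convergent Fourier series. Let $\Lambda^+$ be the subalgebra with no negative powers of $\lambda$. Put $X^\dagger(\lambda)=X(-\lambda)^*$, and call $F$ \emph{unitary} if $F^\dagger F=I$. By the inverse function theorem, every $X$ near $I$ is a product of a unitary loop $\mathcal U(X)$ and an element of $\Lambda^+$ with Hermitian constant term. Both factors are real analytic in $X$.

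Suppose that $\Phi(w)$ is holomorphic with $\Phi^{-1}\Phi'\in\lambda^{-1}\Lambda^+$, and that $\Phi=FB$ with $F$ unitary and $B^{\pm1}\in\Lambda^+$. Comparing powers of $\lambda$ gives
\begin{equation}\label{eq:frame}
F^{-1}dF=\lambda^{-1}\varphi\,dw+\omega+\lambda\varphi^*d\bar w,\qquad\omega^*=-\omega.
\end{equation}
This form is flat for all $\lambda$, which implies that $FF^*|_{\lambda=1}$ is harmonic. Conversely, the frame of a harmonic map gives flat forms \eqref{eq:frame}. We do not keep track of determinants: the positive Hermitian matrices form $\BH^3\times\R$, and we project to the first factor.

For the frame $F_{u_0}$ of a model, \eqref{eq:frame} has the form $U(s)dw+V(s)d\bar w$, where $\|U\|+\|V\|\le C|du_0|$ and
\[
V=\frac1{4z}\begin{pmatrix}\lambda z'&(\lambda+1)(i+kz^2)\\(\lambda-1)(i+\bar kz^2)&-\lambda z'\end{pmatrix}.
\]
Let $F_0$ integrate this form with $F_0(0)=I$. Let $B(s)\in\Lambda^+$ solve $B'=-2VB$ with $B(0)=I$. Then $F_0B$ is holomorphic. Its logarithmic derivative $D=B^{-1}(U-V)B$ does not depend on $\sigma$, so it is constant. Thus
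\[
F_0(w)B(s)=e^{wD},\qquad D^\dagger=D\in\lambda^{-1}\Lambda^+ .
\]
Put $B_\pm=B(\pm L)$ and $\ve=e^{-\pi L/2}$. Given a twist $\vartheta\in\R$, we use the coordinates $\zeta_+=e^{2\pi(w-L-i\vartheta)}$ and $\zeta_-=e^{-2\pi(w+L)}$ on the two boundary circles. They satisfy $\zeta_+\zeta_-=\ve^8e^{-2\pi i\vartheta}$. The \emph{parameters} of the model are
\[
\mathbf q=\big(\vartheta,\ LD,\ U(\pm L),\ V(\pm L);\ \ve,\ L\ve,\ \ve B_\pm,\ \ve B_\pm^{-1}\big).
\]
We call the entries after the semicolon the \emph{small parameters}. Only $\ve B_\pm$ and $\ve B_\pm^{-1}$ lie in an infinite dimensional space, and the next lemma describes them by finitely many numbers.

\begin{lem}\label{lem:frob}
Suppose that for $\theta=\theta_0$ the function $\hat z$ is positive on $(-1,1)$ and vanishes at $\pm1$. For a model with $\theta$ near $\theta_0$, let $\varrho_\pm>0$ be the distance from $\pm1$ to the nearby zero of $\hat z$. Then $\ve B_\pm$ and $\ve B_\pm^{-1}$ are $\Lambda^+$-valued functions of
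\[
(\theta,\ \varrho_\pm,\ \varrho_\pm\log\varrho_\pm,\ \ve\varrho_\pm^{-1/2})
\]
which are analytic in a neighborhood of $(\theta_0,0,0,0)$.
\end{lem}

\begin{proof}
In the variable $\hat s$, the equation for $B$ depends only on $\theta$ and $\lambda$, and it does so analytically. At a zero of $\hat z$ we have $\hat z'^2=1$, so the equation has a simple pole there. Since $\lambda^2-(\lambda+1)(\lambda-1)=1$, the residue has eigenvalues $\pm\frac12$ for every $\lambda\in\BC$. The Frobenius method gives
\[
B=\varrho^{-1/2}\big(B_1+\varrho\log\varrho\,B_2\big),
\]
where $\varrho$ is the distance to the pole and $B_1,B_2$ are analytic in $(\varrho,\theta,\lambda)$ for $|\lambda|<2$. As $\det B=1$, the same holds for $B^{-1}$.
\end{proof}

\subsection{Perturbing the Models}
We write maps near a model as $u=F_{u_0}e^\psi F_{u_0}^*$, with $\psi$ traceless Hermitian and periodic in $\sigma$. Let $|\partial_\sigma|$ be the operator which multiplies $e^{2\pi in\sigma}$ by $2\pi|n|$.

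\begin{lem}\label{lem:neck}
Let $\delta_1>0$ be sufficiently small. Consider models with $|du_0|\le\delta_1$ and $L\|D\|\le C_0$, where $L$ is large in terms of $C_0$ and $\delta_1$. Let $\psi^\circ=(\psi^\circ_+,\psi^\circ_-)$ be functions of mean zero on the circles $|\zeta_\pm|=1$, with $\|\psi^\circ\|_{C^{2,\alpha}}\le\delta_1$. Then there is a neck $F_{u_0}e^\psi F_{u_0}^*$, depending smoothly on all the data, with the following properties.
\begin{enumerate}
\item The boundary values of $\psi$ are $\psi_\pm^\circ$ plus constants, and $|\psi|\le C\|\psi^\circ\|e^{|s|-L}$.
\item The boundary values of $\psi$ in $C^{2,\alpha}$, and its outer normal derivatives in $C^{1,\alpha}$, are given by a fixed analytic map of $(\psi^\circ,\mathbf q)$. This map is also defined and analytic where the small parameters vanish.
\item The derivative with respect to $\psi^\circ$ of the outer normal derivative is within $C\delta_1$ of $|\partial_\sigma|$ in operator norm.
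\end{enumerate}
\end{lem}

\begin{proof}
Represent a periodic holomorphic $\Lambda$-valued function on the strip by a triple $(X_0,X_+,X_-)$, through
\[
X=\ve^3X_0+B_+^{-1}X_+(\zeta_+)B_++B_-^{-1}X_-(\zeta_-)B_-.
\]
Here $X_0$ is constant, and the $X_\pm$ are holomorphic in the unit disk and vanish at $0$. We measure $X_\pm$ by H\"older norms on the circle. The projection to positive Fourier modes is bounded in these norms.

In terms of triples, multiplication is a bounded bilinear map which is analytic in $\vartheta$ and the small parameters. Indeed, the product of a constant term with a $\pm$ term involves two extra factors $B_\pm^{\pm1}$, and these are absorbed by $\ve^3$. In the product of a $+$ term with a $-$ term, we substitute $\zeta_\mp=\ve^8e^{-2\pi i\vartheta}/\zeta_\pm$. This gives a convergent power series in $\ve^8e^{-2\pi i\vartheta}$ with no constant term. The factor $\ve^8$ absorbs the four factors $B_\pm^{\pm1}$ that occur, and the factor $\ve^{-3}$ in the constant component. In the same way, $B_\pm XB_\pm^{-1}$ restricted to $|\zeta_\pm|=1$ is analytic in the triple and in $\mathbf q$.

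Next, every $Z\in\Lambda$ can be written as $D_1-D_2$, in a bounded real linear way, with
\[
D_1^\dagger=D_1,\qquad D_1|_{\lambda=1}=0,\qquad D_2\in\lambda^{-1}\Lambda^+.
\]
To see this, let $Z_-$ be the part of $Z$ of degree at most $-2$. Take $D_1=Z_-+Z_-^\dagger+\lambda^{-1}a+b-\lambda a^*$, where the skew Hermitian matrix $a$ and the Hermitian matrix $b$ are chosen so that $D_1$ vanishes at $\lambda=1$.

Let $\eta$ have the triple $(0,\lambda^{-1}\varphi_+,\lambda^{-1}\varphi_-)$, where $\varphi_\pm\in C^{1,\alpha}$ are small, traceless and independent of $\lambda$. We look for $Z$, and for $X$ with $X_0=0$ and $X_\pm\in C^{2,\alpha}$, such that
\[
\Phi=e^{wD'}(I+X),\quad D'=D+\ve^3D_1,\qquad\text{satisfies}\qquad\Phi^{-1}\Phi'=D+\ve^3D_2+\eta.
\]
The right hand side lies in $\lambda^{-1}\Lambda^+$. The equation reads
\[
X'+\ve^3Z=[X,D]+\eta+X\eta+\ve^3(XD_2-D_1X).
\]
In terms of triples, the left hand side is the isomorphism $(Z,X_\pm)\mapsto(Z,\pm2\pi\zeta\partial_\zeta X_\pm)$. The term $[X,D]$ has components $[X_\pm,U(\pm L)-V(\pm L)]$, of norm at most $C\delta_1\|X\|$. Since
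\begin{equation}\label{eq:growth}
\|B(s)B(s')^{-1}\|\le e^{C\delta_1|s-s'|},
\end{equation}
the small parameters tend to $0$ as $L\to\infty$. The implicit function theorem gives a solution $(Z,X)=O(\|\varphi\|)$, analytic in $(\varphi,\mathbf q)$.

Put $R(s)=e^{-sD}e^{sD'}$ and $Q=B(s)R(s)(I+X)B(s)^{-1}$. Then
\[
\Phi=e^{i\sigma D'}F_0(s)\,Q\,B(s).
\]
The terms of $X$ decay like $e^{2\pi(\pm s-L)}$, and $R-I=O(L\ve^3\|Z\|)$. So \eqref{eq:growth} gives $\|Q-I\|\le C\|\varphi\|e^{|s|-L}$. Hence $\Phi$ has the unitary factor $e^{i\sigma D'}F_0(s)\,\mathcal U(Q)$ on the whole strip. At $\lambda=1$ we have $D'=D$. After the isometry $F_{u_0(0)}$, we therefore obtain a neck in which $\psi$ is the traceless part of $\log\big(\mathcal U(Q)\mathcal U(Q)^*\big)|_{\lambda=1}$.

We have $R(\pm L)=I+L\ve^3R_1$, with $R_1$ an entire function of $LD$, $L\ve^3$ and $D_1$. So $B_\pm R(\pm L)B_\pm^{-1}$ is analytic in $(\varphi,\mathbf q)$. Therefore $Q$ is analytic in these variables on both boundary circles. So is $\partial_sQ$, because $B'=-2VB$ and $R'=RD'-DR$.

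Finally, suppose that $\varphi$, $U(\pm L)$, $V(\pm L)$ and the small parameters vanish. The linearization in $\varphi$ is then $\psi=2(h_\pm+h_\pm^*)$, where $\pm2\pi\zeta\partial_\zeta h_\pm=\varphi_\pm$ and $h_\pm(0)=0$. This is an isomorphism onto boundary values of mean zero, and its outer normal derivative is $|\partial_\sigma|\psi$. By the inverse function theorem we may use $\psi^\circ$ in place of $\varphi$, and all three statements follow.
\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
\emph{Step 1: Cutting.} The conformal structures of the $u_t$ accumulate on a compact set of noded surfaces. Cover this set by finitely many plumbing charts (see \cite{HK}). In such a chart the pieces carry conformal structures which depend analytically on a finite dimensional parameter $m$, and which are fixed near the punctures and nodes. The pieces are joined by cylinders with twists $\vartheta\in[0,1]$. This gives the markings $\phi_t$, and (S2) gives the precompactness in (2).

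Cut each cylinder at a large fixed depth $s_0$ from its two ends. The middle part is a neck, with $s$ increasing towards $\gamma^+$; the orientation of $w$ plays no role. By (S2) and (S3), $L\asymp1/l_\gamma$, and on the neck
\begin{equation}\label{eq:height}
|du|^{-1}\asymp z\asymp L-|s|+s_0,
\end{equation}
with constants independent of $s_0$. Higher derivatives of $u$ are $O(1/s_0)$ by elliptic estimates.

\emph{Step 2: These necks are given by Lemma \ref{lem:neck}.} Let $u_0$ be a model whose endpoints $p_\pm$ are within distance $1$ of $u(\pm L)$. By the maximum principle $d(u,u_0)\le2$, so the height of $u_0$ is also comparable to $L-|s|+s_0$. The interior gradient estimate on the disk $|w|\le L/2$ gives $|du_0|\le C/L$ at $s=0$. Hence $\theta$, $\hat E$ and $LD$ are bounded. Also $|du_0|^2=2z^{-2}+E\le C/s_0^2$ everywhere.

Write the boundary values of $u$ in the frame of $u_0$. Their mean zero parts $\psi^\circ$ are $O(1/s_0)$. For large $s_0$, Lemma \ref{lem:neck} gives a neck with the same $\psi^\circ$ and with means $O(1/s_0)$. The difference between the means for $u$ and those for this neck is a continuous function of $(p_+,p_-)$. It is within $O(1/s_0)$ of the map $p_\pm\mapsto\log\big(F_{p_\pm}^{-1}u(\pm L)F_{p_\pm}^{*-1}\big)$, which is a homeomorphism onto a fixed neighborhood of $0$. By degree theory the difference vanishes for some $(p_+,p_-)$. For this model the two necks have the same boundary values, so they coincide.

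By Lemma \ref{lem:neck}(1) and elliptic estimates, $u$ and $u_0$ are $O(e^{-L})$ apart in $C^1$ at $s=0$. Since $u$ is conformal, $E$ and $\Re k$ are $O(e^{-L})$. Every limit $\theta_0$ of $\theta$ as $t\to\infty$ satisfies the hypothesis of Lemma \ref{lem:frob}, by \eqref{eq:height}. It has $\hat E=0$, so $\hat k\ne0$ by \eqref{eq:model}. By precompactness of the pieces, $\mu_\gamma=\int_{-L}^Lkz^2ds+O(1)$ in any of the charts below. This proves (3).

\emph{Step 3: The matching equations.} We associate the following data with $u_t\circ\phi_t$: the parameter $m$, the holonomies of the pieces, the endpoints of the models relative to the adjacent pieces, the functions $\psi^\circ$, and the parameters $\mathbf q$. By Lemma \ref{lem:frob}, we may replace each $\mathbf q$ by finitely many numbers on which it depends analytically. For now we treat these numbers as independent variables. Only $\psi^\circ$ is then infinite dimensional. The data are precompact as $t\to\infty$, so it suffices to construct $\D$ near one limit point.

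At this point each piece carries a stable surface $u_\infty$. Choose a chart around their holonomies $\rho_\infty$. On each side of $\gamma$, use the coordinates on $\BH^3$ in which $\gamma$ is normalized and $g_{\gamma^\pm}\infty=0$. For $\rho'$ near $\rho_\infty$, a partition of unity gives maps $G_{\rho'}:\widetilde Y\to PSL_2(\BC)$ with $G_{\rho'}(gp)=\rho'(g)G_{\rho'}(p)\rho_\infty(g)^{-1}$. They can be taken analytic in $\rho'$, equal to the identity at $\rho_\infty$, and locally constant in the cusps.

Write $\rho'$-equivariant maps of the truncated piece as $G_{\rho'}\exp_{u_\infty}W$, with $W$ invariant and small in $C^{2,\alpha}$. The harmonic map equation is analytic in $(m,\rho',W)$. Its linearization in $W$ is $\nabla^*\nabla$ plus an endomorphism which is at least $1$, since $u_\infty$ is an isometric immersion. So the Dirichlet problem has a solution which is analytic in $m$, $\rho'$ and the boundary values. When the data come from $u_t\circ\phi_t$, this solution is $u_t\circ\phi_t$. Indeed, the distance between the two maps is subharmonic and zero on the boundary. It is bounded in the cusps, where both maps have $z\asymp s$ and $|du|\le C/s$.

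Take the boundary values supplied by Lemma \ref{lem:neck}(2). We impose two equations: the normal derivatives from the necks and from the pieces match, and the Hopf differential vanishes on a fixed disk. Both are analytic in the data. The linearized Dirichlet-to-Neumann map of the pieces is $|\partial_\sigma|$ plus a compact operator. By Lemma \ref{lem:neck}(3), the derivative of the first equation in $\psi^\circ$ is then $2|\partial_\sigma|$ plus a small operator plus a compact one, so it is Fredholm. By Lyapunov--Schmidt reduction, the solutions near the limit point form a finite dimensional analytic set. We restrict it to a small box, so that it is definable.

\emph{Step 4: The set $\D$.} Adjoin the variables $L$ and $\mu_\gamma$ for each neck. Require that the independent variables of Step 3 are the actual parameters of a model $(\theta,L,\vartheta)$ which satisfies the hypotheses of Lemma \ref{lem:neck}. Require also that the two endpoints have the heights $z(\pm L)$, and that their horizontal displacement is the one given by the model and the twist. The last condition determines $\mu_\gamma$. These conditions involve only restricted analytic functions of $\theta$, algebraic operations, $\exp$ and $\log$. So they define a definable set $\D$.

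At a point of $\D$, the necks and pieces fit together to an equivariant $C^1$ map. It is weakly harmonic and hence smooth. Its Hopf differential is holomorphic and vanishes on a disk, so it vanishes everywhere. The flux $c_\gamma$ is an integral of boundary data, so it is analytic in the data. At finite $L$ every step of the construction is smooth in the data. This proves (1) and (2).
\end{proof}

\section{Compactness for Local Minimal Foliations}\label{sec:compact}

We prove Theorem \ref{thm:compact} by induction on complexity. For the thrice punctured sphere it follows from (S2). By Lemma \ref{lem:ray}, it remains to rule out a pinching ray $(\rho,u_t)$ of type $S$, assuming the theorem for its pieces. We discard an initial segment of the ray when necessary. Constants may depend on the ray.

\subsection{Drift and Flux}
The thick part of a piece $Y$ has bounded diameter, so the values of $f$ on it are comparable. Define the \emph{clock} $\tau_Y$ by letting $\tau_Y(0)=0$ and letting $\dot\tau_Y$ be the maximum of $f$ on this thick part.

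Normalize $\rho(\gamma)$, and let $Y^\pm$ be the pieces on the sides $\gamma^\pm$; they may coincide. By Lemma \ref{lem:cusp}, applied to the limits of the pieces, both sides are almost vertical graphs near a large fixed height. Let $y^\pm(t)$ be their $y$-coordinates at this height and at $x=0$, and put $b_\gamma=y^+-y^-$. With our orientations, $N$ points almost along $\pm\partial_y$ on the side $\gamma^\pm$. Therefore
\begin{equation}\label{eq:drift}
\dot b_\gamma\asymp\dot\tau_{Y^+}+\dot\tau_{Y^-},\qquad\mu_\gamma(t)=ib_\gamma(t)+O(1).
\end{equation}
The second statement follows from Theorem \ref{thm:tame}(2) and (3). As $l_\gamma\to0$, we get $b_\gamma\to\infty$. From now on we use $t=\sum_Y\tau_Y$ as the time parameter; it tends to infinity.

Then $l_\gamma\ge1/(Ct)$, so $\gamma$ is within distance $C\log t$ of the thick parts of $Y^\pm$. For large $t$, (S1) and Lemma \ref{lem:flux} give
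\begin{equation}\label{eq:poly}
-\dot c_\gamma\ge t^{-C}\,\dot b_\gamma,\qquad|\dot c'_\gamma|\le-\dot c_\gamma.
\end{equation}

Let $H\subset T_\rho\X(S)$ consist of the classes which vanish on the curves of $\Gamma$. For $v\in H$ let $v_Y$ be its restriction to $Y$. Using the chart and marking of time $t$, put
\[
|v_Y|_t=|dr_Y(v)|,\qquad\|v\|_t=\sum_Y|v_Y|_t,\qquad\beta_t(v)=d\mu(v)\in\BC^\Gamma.
\]
While $\tau_Y$ changes by a bounded amount, the metric on the thick part of $Y$ changes by a bounded factor. So the marking of $Y$ changes by one of finitely many mapping classes, and $|\cdot|_t$ changes by a bounded factor. Each term $\rho'(g_{\gamma^\pm})\infty$ belonging to $Y$ changes by an integer plus one of finitely many holomorphic functions of $r_Y$. Summing over unit steps of each clock, we find for $t<t'$
\begin{equation}\label{eq:beta}
|\beta_{t'}(v)-\beta_t(v)|\le C\Big(\|v\|_t+\|v\|_{t'}+\sum_Y\int_t^{t'}|v_Y|\,d\tau_Y\Big).
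\end{equation}

Choose a primitive of $v$ with $|d\Xi|\le C\|v\|_t$ on the thick parts, which is constant near each end of each neck. The two constants on a lift of a neck differ by a horizontal translation field. Differentiating the definition of $\mu_\gamma$ shows that this translation is $\beta_{t,\gamma}(v)+O(\|v\|_t)$. The divergence theorem on the necks gives
\begin{equation}\label{eq:area}
\F_{u_t}(v)=\sum_{\gamma\in\Gamma}\big(c_\gamma(t)\Im\beta_{t,\gamma}(v)+c'_\gamma(t)\Re\beta_{t,\gamma}(v)\big)+O(\|v\|_t).
\end{equation}

\subsection{Exponential Behavior on the Pieces}

\begin{lem}\label{lem:dich}
If $\tau_Y\to\infty$, then $T_\rho\X(Y)$ splits into a stable and an unstable subspace, and the projections are bounded for $|\cdot|_t$ uniformly in $t$. There is $\kappa>0$ such that, for $t<t'$ and $\Delta=\tau_Y(t')-\tau_Y(t)$,
\[
|v|_{t'}\le Ce^{-\kappa\Delta}|v|_t\ \text{ for stable }v,\qquad|v|_t\le Ce^{-\kappa\Delta}|v|_{t'}\ \text{ for unstable }v.
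\]
\end{lem}

\begin{proof}
We claim that there is $\tau_0$ such that, for all $v$ and all large $t$,
\[
|v|_t\le\tfrac12\sup\{|v|_{t'}:|\tau_Y(t')-\tau_Y(t)|\le\tau_0\}.
\]
Otherwise there are $t_n\to\infty$ and $v_n$ with $|v_n|_{t_n}=1$, such that $|v_n|_{t}\le2$ whenever $|\tau_Y(t)-\tau_Y(t_n)|\le n$. Every limit of the piece has type $Y$. By Lemma \ref{lem:limit}, the pieces therefore subconverge on bounded intervals of the clock to a flow of type $Y$. The $v_n$ subconverge to a nonzero class which is bounded along this flow. This contradicts Lemma \ref{lem:thick}(2) and the induction hypothesis.

A linear system on a half line which has bounded growth and satisfies the displayed inequality has an exponential dichotomy \cite[Lecture 2]{Cop}. This is the statement of the lemma.
\end{proof}

The clocks may run at very different rates, so we select suitable time intervals. Remove from $[n,2n]$ the times at which some clock equals an integer at most $\log^2n+1$. What remains contains a closed interval $I_n$ of length at least $n/(C\log^2n)$. On $I_n$, each clock either varies by at most $1$ or stays above $\log^2n$.

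Pass to a subsequence along which the variation of each clock on $I_n$ either is bounded or tends to infinity. Let $\A$ be the set of pieces of the second kind. It is nonempty, and
\begin{equation}\label{eq:late}
\tau_Y\ge\log^2n\quad\text{on }I_n,\text{ for }Y\in\A\text{ and large }n.
\end{equation}
Let $\Gamma_\A$ be the set of curves adjacent to a piece in $\A$. We call $r_Y$ for $Y\notin\A$, and $\mu_\gamma$ for $\gamma\notin\Gamma_\A$, the \emph{frozen coordinates}. They take a bounded number of values on $I_n$, since the markings of these pieces do and $\Re\mu_\gamma$ is bounded.

Let $T\subset H$ be the real subspace of classes $v$ which annihilate the frozen coordinates and for which $\F_{u_t}(v)$ is constant in $t$. The first condition does not depend on the chart or the marking. Let $T^s\subset T$ consist of the classes with $v_Y$ stable for all $Y\in\A$. By \eqref{eq:beta}, for $v\in T^s$ the limit $\beta_\infty(v)=\lim\beta_t(v)$ exists, and
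\begin{equation}\label{eq:stable}
|\beta_t(v)-\beta_\infty(v)|\le C\|v\|_t.
\end{equation}
Put $\mathcal W=\beta_\infty(T^s)\subset\BC^\Gamma$.

\begin{lem}\label{lem:W}
For all $v\in T$ and all $t$, we have $\operatorname{dist}(\beta_t(v),\mathcal W)\le C\|v\|_t$.
\end{lem}

\begin{proof}
Fix a complement $T'$ of $T^s$ in $T$, and write $v=v^s+v'$. The classes $v$ and $v'$ have the same unstable components, which we denote collectively by $v^u$. The map $v'\mapsto v^u$ is injective on $T'$. So, for a fixed norm on $H$, we have $|v'|\le C\|v^u\|_0\le C\|v^u\|_t$. Lemma \ref{lem:dich} and \eqref{eq:beta}, applied between $0$ and $t$, now give
\[
\|v'\|_t+|\beta_t(v')|\le C\|v^u\|_t\le C\|v\|_t.
\]
Hence $\|v^s\|_t\le C\|v\|_t$, and we apply \eqref{eq:stable} to $v^s$.
\end{proof}

\subsection{The Contradiction}
Definability lets us integrate Lemma \ref{lem:W}.

\begin{lem}\label{lem:sard}
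If $t_1<t_2$ are the endpoints of $I_n$, then $\operatorname{dist}(\mu(t_2)-\mu(t_1),\mathcal W)\le C$, with $C$ independent of $n$.
\end{lem}

\begin{proof}
Regard each $\D$ as a subset of a Euclidean space with coordinates in the following order: the frozen coordinates $\mathbf a$, the other coordinates of the representation, one flux $c=c_\gamma$, and the original coordinates of $\D$. Decompose $\D$ into $C^1$ cells. Each cell projects to a cell $\C$ in the space of representations, whose slices $\C_{\mathbf a}$ are $C^1$ manifolds.

We claim that, for all but countably many $t$, the tangent space of $\C_{\mathbf a}$ at the point given by $u_t\circ\phi_t$ lies in $T$. There are countably many markings and finitely many cells. So all but countably many $t$ share their chart, marking and cell with another time. The two points have the same representation and, by Lemma \ref{lem:flux}, different values of $c$. Thus $c$ is a free coordinate of the cell. Through our point there is then a $C^1$ family in $\D$ parametrized by $(\rho',c)$, with $\rho'\in\C_{\mathbf a}$.

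Near our point, this family consists of minimal immersions. Their area does not depend on $c$, because the holonomy does not. So for $v$ tangent to $\C_{\mathbf a}$, the derivative $\F(v)$ of the area does not depend on $c$ either. By Lemma \ref{lem:arc}, the members with the original holonomy fill an interval of our flow. Hence $\F_{u_t}(v)$ is constant on an interval, and therefore everywhere. This proves the claim.

Fix a real linear function $\ell$ on $\BC^\Gamma$ which vanishes on $\mathcal W$. Let $G_{\mathbf a}\subset\C_{\mathbf a}$ be the set of points at which
\[
|d(\ell\circ\mu)|\le C_1\sum_Y|dr_Y|
\]
on the tangent space of $\C_{\mathbf a}$. These sets form a definable family. If $C_1$ is large, then by the claim and Lemma \ref{lem:W} they contain the points given by all but countably many $t$.

The set $\ell\circ\mu(G_{\mathbf a})\subset\R$ has a bounded number of components. Its measure is also bounded. To see this, choose a section of $\ell\circ\mu$ over it, definably in $\mathbf a$. The domain splits into a bounded number of points and intervals, on each of which the section is $C^1$ and every real coordinate of every $r_Y$ is monotone. These coordinates are bounded, so $\int\sum_Y|dr_Y|\le C$ along the section. By the definition of $G_{\mathbf a}$, the measure is at most $CC_1$.

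Since $\mathbf a$ takes a bounded number of values on $I_n$, the numbers $\ell(\mu(t))$ lie in a bounded number of intervals of bounded length, for all but countably many $t\in I_n$. By \eqref{eq:drift}, $|\mu(t)-\mu(t')|\le C$ when $|t-t'|\le1$. So $\ell\circ\mu$ has bounded oscillation on $I_n$. We apply this to a basis of the annihilator of $\mathcal W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Put $\Delta b_\gamma=b_\gamma(t_2)-b_\gamma(t_1)$. By \eqref{eq:drift} this is at most $Cn$, and it tends to infinity for $\gamma\in\Gamma_\A$. By Lemma \ref{lem:sard} there is $v\in T^s$ with $|v|\le Cn$ such that $\beta=\beta_\infty(v)$ satisfies
\[
\beta_\gamma=i\Delta b_\gamma+O(1)\ \text{ for }\gamma\in\Gamma_\A,\qquad\beta_\gamma=0\ \text{ otherwise}.
\]
By Lemma \ref{lem:dich} and \eqref{eq:late}, $\|v\|_t\le Cne^{-\kappa\log^2n}$ on $I_n$. Since $\F_{u_{t_1}}(v)=\F_{u_{t_2}}(v)$, equations \eqref{eq:area} and \eqref{eq:stable} give
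\[
\sum_{\gamma\in\Gamma_\A}\Big(\big(c_\gamma(t_1)-c_\gamma(t_2)\big)\Im\beta_\gamma+\big(c'_\gamma(t_1)-c'_\gamma(t_2)\big)\Re\beta_\gamma\Big)=O\big(ne^{-\kappa\log^2n}\big).
\]
By \eqref{eq:poly}, each term of the sum is at least $\big(c_\gamma(t_1)-c_\gamma(t_2)\big)(\Delta b_\gamma-C)$, which exceeds $n^{-C}$ for large $n$. The right hand side is smaller than every power of $n$. This contradiction completes the induction.
\end{proof}

\section{Minimal Surfaces in Geometrically Infinite Ends}\label{sec:ends}

Fix a geometrically infinite end $\E=S\times[0,\infty)$ of $\M$. For $s>0$, let $\mathcal O(s)$ be the family of sets $\Omega$ of finite perimeter with $\E_s\subset\Omega\subset\E_{s'}$ for some $s'$. Let $P(\Omega)$ be the perimeter in the interior of $\E$, and let $a(s)$ be its infimum over $\mathcal O(s)$. Together with $S_0$, a surface from Lemma \ref{lem:ends}(1) bounds an integral chain. By the coarea formula, the set where this chain has positive multiplicity has perimeter at most $2\pi|\chi(S)|$. So $a(s)$ increases to a limit $a\le2\pi|\chi(S)|$.

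\subsection{Trapping Minimizers}
Let $\E^Z$ be $\E$ with the parts $\{z>Z\}$ of its half cusps removed. We say that $\Omega$ \emph{bisects} a set if it contains exactly half of its volume.

\begin{lem}\label{lem:trap}
Let $B_n\subset\E^{Z_0}$ be an exiting sequence of nonempty bounded open sets. Suppose there are $s,\eta>0$ such that every $\Omega\in\mathcal O(s)$ which bisects some $B_n$ has $P(\Omega)\ge a+\eta$. Then the conclusion of Theorem \ref{thm:main} holds for $\E$.
\end{lem}

\begin{proof}
For a compact set $K\subset\E^Z$, let $K^+$ be the unit neighborhood of the union of $K$ and the Margulis tubes meeting it. This set is bounded, and it exits as $K$ does. A tube contains no closed minimal surface. So, by the monotonicity formula, a properly embedded minimal surface in $K^+$ which meets $K$ has area at least some $c(Z)>0$.

Put $c_0=c(Z_0)$, and choose $Z$ so that $S_r\setminus\E^Z$ has area less than $c_0/3$. The hypothesis persists when we decrease $\eta$ and increase $s$. So we may assume $\eta<c_0/3$ and $a(s)>a-c_0/3$.

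Take $m$ large, and choose $\Omega_0\in\mathcal O(s)$ containing $B_m$ with $P(\Omega_0)<a+\eta$. Choose a later $B_n$ disjoint from $\Omega_0$. Let $K=\E^{Z_0}\cap(S\times[s_1,s_2])$ contain $B_m\cup B_n$, and take $s'$ large. We can arrange that between $S_s$ and $K^+$ there are more than $(a+\eta)/c(Z)$ disjoint sets of the form $(S_r\cap\E^Z)^+$, and likewise between $K^+$ and $S_{s'}$.

Minimize $P$ among the sets $\E_s\subset\Omega\subset\E_{s'}$ which contain at least half of $B_m$ and at most half of $B_n$. A minimizer exists because $\E_{s'}$ has finite volume, and $P(\Omega)<a+\eta$. So $\Omega$ bisects neither set, and the volume constraints do not restrict small variations. Between $S_s$ and $S_{s'}$, its boundary is therefore a smooth stable minimal surface. This surface meets $K$, so it has area at least $c_0$ in $K^+$. It misses the connected sets $S_{r_1}\cap\E^Z$ and $S_{r_2}\cap\E^Z$, for some level $r_1>s$ below $K^+$ and some level $r_2<s'$ above it.

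If the first of these sets were outside $\Omega$, then
\[
P(\Omega\cap\E_{r_1})\le P(\Omega)-c_0+c_0/3<a(s),
\]
which is impossible. Using $\Omega\cup\E_{r_2}$, we see in the same way that the second set is outside $\Omega$.

Replace $\Omega$ by $(\Omega\cup\E_{r_1})\cap\E_{r_2}$. Any new boundary lies in the half cusps. It is covered by the projection in the $y$-direction of the boundary that was removed, and this projection does not increase area. So the new set is also a minimizer, and its boundary avoids $S_s$ and $S_{s'}$. That boundary is a complete, properly embedded, stable minimal surface of finite area. Since $s$ is arbitrarily large, we obtain a disjoint exiting sequence.

If $S$ is closed, some component of each boundary is homologically nontrivial in $\E$. Take two such components with a level surface between them. They bound a compact irreducible region with minimal boundary, in which the level surface is incompressible. This region contains no closed one-sided surface. By \cite{MSY,HS}, it contains an embedded least area surface isotopic to the level surface. We apply this to an exiting sequence of disjoint regions.
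\end{proof}

\subsection{Geometric Limits}
A \emph{limit of $\E$} is a geometric limit of $(\M,p_n)$, where $p_n$ exits $\E$ and the injectivity radius at $p_n$ is bounded below. It has infinite volume, because the thick part of $\M$ is connected and unbounded.

\begin{lem}\label{lem:fol}
Suppose the conclusion of Theorem \ref{thm:main} fails for $\E$. Then every limit $\M_\infty$ of $\E$ contains an embedded leaf, of a type $Y$ with $|\chi(Y)|\le C|\chi(S)|$. The foliated manifold $\N$ of Lemma \ref{lem:thick} covers $\M_\infty$ with degree at most $|\chi(Y)|$.
\end{lem}

\begin{proof}
Let $B\subset\M_\infty$ be a small ball, and let $B_n\subset\E$ be its approximations. The hypothesis of Lemma \ref{lem:trap} fails. So there are $n_j\to\infty$ and $\Omega_j\in\mathcal O(j)$ which bisect $B_{n_j}$ and have $P(\Omega_j)<a+1/j$. They subconverge locally to a set $\Omega_\infty\subset\M_\infty$ of perimeter at most $a$ which bisects $B$.

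This set minimizes perimeter under compact perturbations. Indeed, a better competitor could be pasted into $\Omega_j$. This would give sets in $\mathcal O(s_j)$, with $s_j\to\infty$, whose perimeters stay a definite amount below $a$.

Shrinking $B$ to a point and using the compactness of minimizers, we find a minimizing boundary of area at most $a$ through every point of $\M_\infty$. Its components are complete, two-sided and stable, so they have bounded curvature. By Huber's theorem and Gauss--Bonnet, they have finite type with $|\chi|\le Ca$.

There are uncountably many such components, but only countably many types $Y$ and homomorphisms $\pi_1Y\to\pi_1\M_\infty$. So uncountably many have the same type and holonomy. The space of smooth maps $\widetilde Y\to\BH^3$ is second countable, so one of these is a limit of others. It is a leaf.

By Theorem \ref{thm:compact} and Lemma \ref{lem:thick}, the corresponding cover $\N$ is doubly degenerate. The covering is finite by Lemma \ref{lem:ends}(2), and its degree divides $\chi(Y)$.
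\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the conclusion fails for $\E$. By Lemmas \ref{lem:fol} and \ref{lem:thick}, there is $\epsilon=\epsilon(S)$, smaller than the Margulis constant, such that no limit of $\E$ has a closed geodesic of length at most $\epsilon$. Call a point \emph{thin} if it lies on an essential loop shorter than $\epsilon$, and \emph{thick} otherwise.

There is $D_0$ such that, in every limit $\M_\infty$, every thick point is within distance $D_0$ of \emph{each} component of the thin part. Indeed, such a component is a cusp, and it is covered by a cusp of $\N$. A lift of the thick point lies in the thick part of a leaf of $\N$. This leaf enters every cusp of $\N$, and by Theorem \ref{thm:compact} its thick part has bounded diameter.

Suppose that $\E$ contains infinitely many closed geodesics shorter than $\epsilon$. The corresponding components $\mathbf T_n$ of the thin part are bounded, and they exit $\E$. The thick part of $\M$ is connected and unbounded, so there are thick points $p_n$ at distance exactly $D_0+1$ from $\mathbf T_n$.

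Pass to a limit $(\M_\infty,p)$. The points of $\overline{\mathbf T}_n$ nearest to $p_n$ converge to a point in the closure of a component of the thin part. This component is within distance $D_0$ of $p$. By geometric convergence, its points are approximated by points of $\mathbf T_n$. Hence $d(p_n,\mathbf T_n)\le D_0+o(1)$, which is a contradiction.
\end{proof}

Corollary \ref{cor:dd} follows, since one of the two ends has unbounded geometry.

\begin{proof}[Proof of Theorem \ref{thm:alt}]
Suppose the first statement fails for an end $\E$ without cusps. By Theorem \ref{thm:main}, $\E$ has bounded geometry, so its limits have no cusps. Lemma \ref{lem:fol} then gives a leaf whose type $Y$ is closed. Let $\mathcal L\subset\X(Y)\times\mathrm{Teich}(Y)$ be the set of holonomies and conformal structures of leaves. By Theorem \ref{thm:compact} and Lemma \ref{lem:limit}, $\mathcal L$ is compact modulo the mapping class group.

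Include $\rho$ as a parameter in the proof of Lemma \ref{lem:arc}. The minimal surfaces near a leaf are then the zeros of an analytic function $\Psi(\rho,r)$. The leaves among them form a product $R\times I$, where $R=\{\rho:\Psi(\rho,\cdot)\equiv0\}$ is an analytic set, and the flow moves only $r$. The coordinates $(\rho,r)$ embed smoothly in $\X(Y)\times\mathrm{Teich}(Y)$. This is because the derivative of the conformal structure in $r$ pairs with $A$ to give a nonzero multiple of $\int f|A|^2=2\int f$.

Remove from $\mathcal L$ the points near which it is a $C^2$ submanifold, and repeat. In the local coordinates the remainders are subanalytic, and their dimensions decrease. The last nonempty set in this sequence is a closed submanifold which is invariant under the flow and the mapping class group. Its quotient by a torsion free subgroup of finite index is compact. With the normalization $\int f=1$, it carries a $C^1$ flow without fixed points.

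The normal bundle of this flow embeds in $T\X(Y)$. By Lemma \ref{lem:thick}(2), the linearized flow on it has no nonzero bounded orbit. Such a linear flow is hyperbolic over each minimal set \cite{SS}, and the Anosov closing lemma gives a periodic orbit. For this orbit, the manifold $\N$ has an orientation preserving isometry which translates its foliation. The quotient is a closed hyperbolic $3$-manifold fibered by minimal surfaces.
\end{proof}

\begin{rem}
Suppose that $\M=S\times\R$ is doubly degenerate with bounded geometry. Its limits are again homeomorphic to $S\times\R$, as in the proof of \cite[Theorem 4.3]{CHLV}. The leaf in Lemma \ref{lem:fol} is embedded and incompressible, so it is isotopic to $S$, and $\N=\M_\infty$. Thus our results contain \cite[Theorem 1.2]{CHLV}.
\end{rem}

\section{Final Remarks}\label{sec:final}

\subsection{Summary of Existence Results}
Let $\E\simeq S\times[0,\infty)$ be a geometrically infinite end. The ambient manifold may be a product or a handlebody, and it may have rank-1 cusps.
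\begin{itemize}
\item \textbf{$\E$ has infinitely many geodesics shorter than $\epsilon(S)$:} It contains infinitely many disjoint, embedded, stable minimal surfaces of finite area (Theorem \ref{thm:main}). This includes all ends with unbounded geometry.
\item \textbf{$\E$ has only finitely many such geodesics:} Either the same conclusion holds, or every limit of $\E$ has a finite cover with a minimal foliation (Lemma \ref{lem:fol}). If $S$ is closed, the second case requires a minimal fibration of a closed hyperbolic $3$-manifold (Theorem \ref{thm:alt}).
\end{itemize}

\subsection{Open Questions}
The natural final statement is that \emph{every} geometrically infinite end contains infinitely many minimal surfaces; compare \cite[Question 7.3]{CHLV}. We have not proved this. For ends without cusps it would follow from a negative answer to the following question, which our argument does not address because no neck forms along a fibration.

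\begin{question}[\cite{Ha}]
Can a closed hyperbolic $3$-manifold be fibered by minimal surfaces?
\end{question}

Theorem \ref{thm:compact} shows that the leaves of a given type form a compact set modulo mapping classes. We do not know that its flow lines are isolated.

\begin{question}
Are there only finitely many flows of each type, up to mapping classes?
\end{question}

Finally, our constants come from compactness arguments.

\begin{question}
Can $\epsilon(S)$ be made explicit, or independent of $S$?
\end{question}

\end{document}
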